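\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,stmaryrd,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lip}{\mathcal{L}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[corollary]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Ballot Problems for Self-Avoiding Walks]{Ballot Problems for Self-Avoiding Walks in Cones and Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider self-avoiding walks on $\Z^d$, $d\ge5$, that stay above the graph of an arbitrary Lipschitz function. We show that the number of such walks of length $n$ is asymptotic to a constant multiple of $\mu^nQ(n)$, with a polynomial error term. Here $\mu$ is the connective constant and $Q$ is the survival probability of Brownian motion in the same domain. This determines the critical exponent and the scaling limit in every wedge and every convex cone. We also count self-avoiding walks under a bidirectional ballot condition in a cone. Finally, we prove that the generating function of self-avoiding walks in a wedge is not D-finite if the angle is an irrational multiple of $\pi$.
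\end{abstract}
\maketitle

\section{Introduction}

A ballot problem asks how many lattice paths remain in a given region. In one dimension, very precise answers are available. For instance, let $B_n$ count the $\pm1$ sequences of length $n$ whose prefixes and suffixes all have positive sum. These are the bidirectional ballot sequences of Zhao~\cite{Zhao}. Bousquet-M\'elou and Ponty~\cite{BP} proved $B_n\sim2^n/(4n)$, and Hackl, Heuberger, Prodinger and Wagner~\cite{HHPW} found the full expansion and the limit law of the height. With more candidates, the half-line becomes a cone. Denisov and Wachtel~\cite{DW} showed that a centered random walk stays in a cone with probability of order $n^{-p/2}$, where $p$ is the degree of the positive harmonic function of the cone.

We solve the corresponding problems for self-avoiding walks in five or more dimensions. These walks have neither independent steps nor a Markov property.

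\begin{definition}[Lipschitz domains and admissible walks]
Let $e\in\R^d$ be a unit vector, and write $v^\perp=v-(v\cdot e)e$. Given a Lipschitz function $\varphi\colon e^\perp\to\R$ with $\varphi(0)=0$, set
\[ H(v):=v\cdot e-\varphi(v^\perp),\qquad D:=\{v\in\R^d: H(v)>0\}. \]
We call $D$ a \emph{Lipschitz domain}, and a \emph{Lipschitz cone} if $\varphi$ is positively homogeneous of degree one.

A \emph{self-avoiding walk} of length $n$ is a nearest-neighbor path $\omega=(\omega_0,\dots,\omega_n)$ in $\Z^d$ with $\omega_0=0$ and distinct vertices. It is \emph{admissible} for $x\in\R^d$ if $x+\omega_i\in D$ for $1\le i\le n$. We write $c_n$ for the number of all self-avoiding walks of length $n$, and $c_n^D(x)$ for the number of admissible ones. The point $x$ is \emph{free} if admissible walks reach arbitrarily large values of $H(x+\omega_n)$.
\end{definition}

Every open convex cone other than $\R^d$ is a Lipschitz cone, and so is every wedge of angle less than $2\pi$. All points of $D$ far enough from the boundary are free. The notion only excludes starting points trapped in a narrow part of $D$.

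\begin{definition}[Bidirectional walks]
The \emph{reversal} of a walk $\omega$ of length $n$ is given by $\omega^*_i:=\omega_n-\omega_{n-i}$. For a Lipschitz cone $K$, let $b_n^K(x,y)$ be the number of self-avoiding walks $\omega$ of length $n$ such that $\omega$ is admissible for $x$ and $\omega^*$ is admissible for $y$.
\end{definition}

For unconfined walks with $d\ge5$, Hara and Slade~\cite{HS1,HS2} proved $c_n\sim A\mu^n$ and convergence to Brownian motion. Hammersley and Whittington~\cite{HW} showed that confinement to a wedge does not change the growth rate $\mu$. Since the work of Cardy~\cite{Cardy} and of Guttmann and Torrie~\cite{GT}, the correction to $\mu^n$ has been expected to be a power of $n$ that varies continuously with the angle. We know of no proof of this on $\Z^d$ in any dimension. The closest result in the literature appears to be that of Duminil-Copin and Panis~\cite{DP}, who estimate the half-space two-point function of the weakly self-avoiding walk up to constants.

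For Markov processes, much more is known. Scaling limits in cones are obtained in~\cite{DuW}, and Markov chains in cones are treated in~\cite{DZ}. In general Lipschitz domains there are estimates up to constants~\cite{Var} and a construction of the discrete harmonic function~\cite{MuS}.

Our main result, Theorem~\ref{thm:main}, states that for $d\ge5$, every Lipschitz domain and every free point $x$,
\[ c_n^D(x)=V(x)\,\mu^n\,Q(n)\,\bigl(1+O(n^{-\varepsilon})\bigr),\qquad V(x)>0, \]
where $Q(n)$ is the probability that Brownian motion started at $e$ stays in $D$ up to time $n$. The theorem also compares the laws of the two confined paths. For a cone $K$ we obtain
\[ c_n^K(x)\sim \text{const}\cdot\mu^nn^{-p/2},\qquad b_n^K(x,y)\sim\text{const}\cdot\mu^nn^{-p} \]
in Theorems~\ref{thm:cone} and~\ref{thm:bi}. In a wedge of angle $\vartheta$ we have $p=\pi/\vartheta$, which leads to the non-D-finiteness statement of Corollary~\ref{cor:wedge}. Earlier statements of that kind concern directed subclasses~\cite{JPR} or anisotropic generating functions~\cite{Rech}.

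The difficulty is that $Q(n)$ can be an arbitrarily high power of $1/n$, whereas the lace expansion decouples the walk only up to a small power. We therefore never expand inside $D$. In Section~\ref{sec:lace} we prove an invariance principle with a polynomial rate that holds after \emph{every} prescribed initial segment. Its error is thus proportional to the probability of having survived so far. In Section~\ref{sec:main} we use it to pass from length $k$ to length $k^{1+\theta}$, with $\theta$ so small that survival over this stretch is more likely than the error. The boundary Harnack principle, discussed in Section~\ref{sec:BM}, then separates the dependence on the initial segment from the dependence on the length. Cones are the subject of Section~\ref{sec:cones}.

Two of the ideas have earlier sources. Cutting the lace expansion at a fixed time is a standard device, see \cite{Lawler} and \cite[Chapters~5 and~6]{MS}. Separating a short initial segment from a Brownian remainder is central in~\cite{DW}, and a scale-by-scale comparison is used for the Lorentz gas in a half-infinite tube in~\cite{DN}.

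\section{The Lace Expansion and Walks with a Given Past}\label{sec:lace}

Throughout, $d\ge5$. The letters $c$, $C$, $\varepsilon$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $d$ and $D$. A quantity is \emph{negligible} if it decays faster than every power of the large parameter.

We write $\Prob_n$ and $\E_n$ for the uniform distribution on self-avoiding walks of length $n$, and $\Prob_n^k$ for the law of $\omega[0,k]=(\omega_0,\dots,\omega_k)$ under $\Prob_n$. Reversal preserves $\Prob_n$. Let $c_n(v)$ count the walks with $\omega_n=v$, and put $\bar c_n:=c_n\mu^{-n}$.

We use four results of Hara and Slade~\cite{HS1,HS2}; see also \cite[Chapter~6]{MS}. There are $A,\sigma>0$ such that
\begin{gather}
\bar c_n=A+O(n^{-1/4}),\qquad \E_n|\omega_n|^2=d\sigma^2n\,(1+O(n^{-1/5})),\label{eq:HS1}\\
\sup_v\sum_{n\ge0} n^{5/4}c_n(v)\mu^{-n}<\infty,\label{eq:HS2}\\
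\sum_{n\ge0} c_n(v)z^n\le C\exp\bigl(-c(1-\mu z)^{1/2}|v|\bigr)\qquad(0<z<1/\mu),\label{eq:HS3}\\
\mathsf B(1+\mathsf B)<1,\qquad\text{where }\mathsf B:=\sum_{v\ne0}\Bigl(\sum_{n\ge0} c_n(v)\mu^{-n}\Bigr)^2.\label{eq:HS4}
\end{gather}
Estimate~\eqref{eq:HS3} follows from their asymptotics for the correlation length. A stronger form is proved in~\cite{Liu}.

By~\eqref{eq:HS1}, $\bar c_n$ is bounded above and below. Subwalks of a self-avoiding walk are self-avoiding. Hence any bounded number of non-overlapping subwalks have a joint law that is at most $C$ times a product of uniform laws. We call this \emph{domination}.

Taking $\mu z=1-1/(2m)$ in~\eqref{eq:HS3} gives $c_j(v)\mu^{-j}\le Ce^{-c|v|/\sqrt m}$ for $j\le m$. Together with domination, this shows that for $m\le n\le N$,
\begin{equation}\label{eq:osc}
|\omega_j-\omega_i|\le\sqrt m\log^2n\qquad\text{for all }i\le j\le\min(n,i+m),
\end{equation}
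except on an event whose $\Prob_N$-probability is negligible in $n$, uniformly in $m$ and $N$.

Now let $\eta$ be any nearest-neighbor path of length $\ell\ge1$. A pair $i<j$ \emph{covers} the integers strictly between $i$ and $j$. Define $J(\eta):=\sum_{\mathcal G}(-1)^{|\mathcal G|}$, where $\mathcal G$ runs over the sets of pairs $i<j$ with $\eta_i=\eta_j$ that together cover $1,\dots,\ell-1$. Summing over paths of length $\ell$ from $0$, put
\[ \Pi_\ell:=\mu^{-\ell}\sum_\eta J(\eta),\qquad \pi_\ell:=\mu^{-\ell}\sum_\eta|J(\eta)|. \]
The following estimate is standard. We recall how it follows from the results above.

\begin{lemma}\label{lem:pi}
We have $\sum_{\ell\ge1}\ell^{5/4}\pi_\ell<\infty$.
\end{lemma}
\begin{proof}
For $\ell\ge2$, the resummation of Brydges and Spencer~\cite{BrS} writes $J$ as a signed sum over laces with $r\ge1$ edges. For $r=1$, the path is a self-avoiding return to $0$, and~\eqref{eq:HS2} applies.

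For $r\ge2$, the lace cuts the path into $2r-1$ self-avoiding lines, of which at most $r-2$ may be empty. Their lengths satisfy $\ell^{5/4}\le(2r)^{1/4}\sum_i\ell_i^{5/4}$. The sum over such configurations is at most the supremum norm of any one line times the $\ell^2$ norms of all the others, see \cite[Section~5.4]{MS} or \cite[Chapter~4]{Slade}. We apply~\eqref{eq:HS2} to the line carrying the weight $\ell_i^{5/4}$. The total contribution is then at most $Cr^{5/4}\mathsf B^{r/2}(1+\mathsf B)^{(r-2)/2}$, which is summable by~\eqref{eq:HS4}.
\end{proof}

\begin{lemma}\label{lem:mix}
Let $k,l\ge0$ be integers and let $g\ge1$. The following approximations hold in total variation, with error $O(g^{-1/4})$.
\begin{enumerate}
\item[(i)] If $n,n'\ge k+g$, then $\Prob_n^k\approx\Prob_{n'}^k$.
\item[(ii)] If $n\ge k+g+l$, then the law of $(\omega[0,k],\omega^*[0,l])$ under $\Prob_n$ is approximately $\Prob_n^k\otimes\Prob_n^l$.
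\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $g\ge8$. Let $n\ge k+g+l$ and $m:=k+\lfloor g/2\rfloor$. Let $S(\omega)$ be the indicator that a path has distinct vertices. By inclusion--exclusion, $S(\omega)=\sum_{\mathcal G}(-1)^{|\mathcal G|}$, summed over all sets of pairs $i<j$ with $\omega_i=\omega_j$. We group the terms by the largest uncovered integer $s\le m$ and the smallest uncovered integer $t>m$. This gives
\[ S(\omega)=\sum_{0\le s\le m<t\le n}S(\omega[0,s])\,J(\omega[s,t])\,S(\omega[t,n]). \]

After division by $c_n$, the terms with $t-s>g/4$ have total absolute mass at most $C\sum_{\ell>g/4}\ell\pi_\ell=O(g^{-1/4})$. In the other terms, $s\ge k+g/4$ and $n-t\ge l+g/4$. Up to $O(g^{-1/4})$, the law in (ii) is therefore
\begin{equation}\label{eq:mixture}
\sum_{\substack{s\le m<t\\ t-s\le g/4}}\bar c_s\,\Pi_{t-s}\,\frac{\bar c_{n-t}}{\bar c_n}\;\Prob_s^k\otimes\Prob_{n-t}^l .
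\end{equation}
By Lemma~\ref{lem:pi}, the absolute values of the coefficients have a bounded sum.

First take $l=0$. Since $\bar c_{n-t}/\bar c_n=1+O(g^{-1/4})$, the measure~\eqref{eq:mixture} is independent of $n$ up to the permitted error. This proves (i). For general $l$, part (i) lets us replace each product in~\eqref{eq:mixture} by $\Prob_n^k\otimes\Prob_n^l$. Comparing total masses shows that the coefficients sum to $1+O(g^{-1/4})$, and (ii) follows.
\end{proof}

Let $W$ be Brownian motion from $0$ with covariance matrix $\sigma^2I$. Let $\Lip$ be the set of functions $F\colon C([0,1],\R^d)\to[-1,1]$ that are $1$-Lipschitz for the supremum norm. For a walk of length at least $n$, put $\hat\omega^n(t):=\omega_{nt}/\sqrt n$ for $0\le t\le1$, with linear interpolation.

\begin{proposition}\label{prop:IP}
Uniformly in $N\ge n$ and $F\in\Lip$, we have $\E_NF(\hat\omega^n)=\E F(W)+O(n^{-\varepsilon})$.
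\end{proposition}
\begin{proof}
For large $n$, let $s:=\lfloor n^{1/240}\rfloor$, $R:=s^{12}$, $m:=\lfloor n/R\rfloor$ and $g:=\lceil n^{1/4}\rceil$. Divide the first $Rm$ steps into $R$ blocks of length $m$. The \emph{core} of a block consists of all its steps except the first $g$ and the last $g$.

As far as the cores are concerned, Lemma~\ref{lem:mix}(i) allows us to take $N=Rm$. Under $\Prob_{jm}$, the first $(j-1)m-g$ steps and the last $m-g$ steps are approximately independent by (ii). By (i), their laws are approximately those they have under $\Prob_{(j-1)m}$ and $\Prob_m$. By induction on $j$, the cores can be coupled to those of $R$ independent samples from $\Prob_m$, with failure probability $O(Rg^{-1/4})=O(n^{-1/80})$. The steps outside the cores affect positions by $O(Rg)=O(n^{3/10})$.

Let $\xi_1,\dots,\xi_R$ be the endpoints of these samples, divided by $\sqrt m$. By lattice symmetry, \eqref{eq:HS1} and~\eqref{eq:osc}, they are centered, have covariance $\sigma^2(1+O(m^{-1/5}))I$, and satisfy $\E|\xi_j|^3=O(\log^6n)$.

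Outside a negligible event, both $\hat\omega^n$ and $W$ are within $O(s^{-1/2}\log^2n)$ of their polygonal interpolations at the times $j/s$. It thus suffices to replace the $\xi_i$ by Gaussian vectors in $\E f(v)$, where
\[ v=\Bigl(R^{-1/2}\sum_{i\le jR/s}\xi_i\Bigr)_{1\le j\le s}\in\R^{ds} \]
and $f$ is $1$-Lipschitz and bounded by $1$.

We use Lindeberg's method. Convolution with a Gaussian of covariance $s^{-2}I$ changes $f$ by $O(s^{-1/2})$. Afterwards, its second and third directional derivatives are $O(s^2)$ and $O(s^3)$. Each $\xi_i$ contributes a vector of norm at most $\sqrt{s/R}\,|\xi_i|$ to $v$. Replacing the $\xi_i$ one at a time and using Taylor's formula, we incur the total error
\[ O\bigl(s^3m^{-1/5}+s^{9/2}R^{-1/2}\log^6n\bigr)=O(n^{-\varepsilon}).\qedhere \]
\end{proof}

The next proposition is the key estimate. It makes no assumption on the initial segment $\alpha$.

\begin{proposition}\label{prop:past}
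For every self-avoiding walk $\alpha$ of length $k\ge1$, there is a number $0\le w(\alpha)\le C/c_k$ with the following property. Put $\beta_i:=\omega_{k+i}-\omega_k$. Then, uniformly in $\alpha$, $m\ge k$, $N\ge k+m$ and $F\in\Lip$,
\[ \E_N\bigl[F(\hat\beta^m);\ \omega[0,k]=\alpha\bigr]=w(\alpha)\,\E F(W)+O(k^{-\varepsilon}/c_k). \]
\end{proposition}
\begin{proof}
We may assume that $k$ is large. Writing $\alpha\beta$ for concatenation, the left-hand side equals
\[ \frac{c_{N-k}}{c_N}\,\E_{N-k}\bigl[F(\hat\beta^m)\,S(\alpha\beta)\bigr],\qquad\text{and}\qquad \frac{c_{N-k}}{c_N}=\mu^{-k}(1+O(k^{-1/4})). \]
Let $I_\alpha:=S(\alpha\,\beta[0,g])$. If $I_\alpha\ne S(\alpha\beta)$, then $\beta$ visits one of $k+1$ prescribed points after time $g$. By domination and~\eqref{eq:HS2}, this has probability at most
\begin{equation}\label{eq:hit}
C(k+1)\sup_v\sum_{j>g}c_j(v)\mu^{-j}\le Ckg^{-5/4}.
\end{equation}
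We choose $g:=\lceil k^{9/10}\rceil$, so that this bound is $O(k^{-1/8})$.

Let $\widetilde F$ be the value of $F$ when the first $2g$ steps of $\beta$ are set to zero. By~\eqref{eq:osc}, $\E_{N-k}|F(\hat\beta^m)-\widetilde F|=O(k^{-1/20}\log^2k)$. The steps determining $I_\alpha$ and those determining $\widetilde F$ are separated by $g$ steps. Hence Lemma~\ref{lem:mix} gives
\[ \E_{N-k}[I_\alpha\widetilde F]=\E_k[I_\alpha]\;\E_{N-k}[\widetilde F]+O(g^{-1/4}). \]
By Proposition~\ref{prop:IP}, $\E_{N-k}\widetilde F=\E F(W)+O(k^{-\varepsilon})$. The claim follows with $w(\alpha):=\mu^{-k}\E_k[I_\alpha]$.
\end{proof}

\section{Brownian Motion in Lipschitz Domains}\label{sec:BM}

Fix a Lipschitz domain $D$, and let $L\ge1$ be a Lipschitz constant of $H$. For $y\in\R^d$ and $F\in\Lip$, define
\[ \Psi_t^F(y):=\E\bigl[F(y/\sqrt t+W);\ y+\sqrt t\,W[0,1]\subset D\bigr],\qquad Q(t):=\Psi_t^1(e). \]
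Thus $\Psi_t^1(y)$ is the probability that $y+W$ stays in $D$ up to time $t$. Let $\Gamma_t(y,z)$ be the transition density of this process, killed on leaving $D$.

We need the following forms of the boundary Harnack principle, see Gyrya and Saloff-Coste \cite[Chapters~4 and~5]{GSC}. There is a unique positive harmonic function $h$ on $D$ that vanishes continuously on $\partial D$ and has $h(e)=1$. For $y,y',z\in D$ with $|y-y'|\le2\sqrt t$,
\begin{equation}\label{eq:BHP}
\Psi_t^1(y)\asymp\frac{h(y)}{h(y+\sqrt t\,e)},\qquad
\Bigl|\frac{\Gamma_t(y,z)}{h(y)}-\frac{\Gamma_t(y',z)}{h(y')}\Bigr|\le C\Bigl(\frac{|y-y'|}{\sqrt t}\Bigr)^{c}\,\frac{\Gamma_{2t}(y',z)}{h(y')}.
\end{equation}
We set $h=0$ outside $D$. The first estimate and the interior Harnack inequality provide an exponent $a\ge1$ such that, for $1\le s\le t$, $r\ge1$ and $|y|\le r$,
\begin{equation}\label{eq:doubling}
Q(s)\le C(t/s)^aQ(t),\qquad h(y)\le Ch(re)\asymp1/Q(r^2).
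\end{equation}
In particular $Q(t)\ge ct^{-a}$, so negligible quantities remain negligible after division by $Q(t)$. Integrating the second estimate in~\eqref{eq:BHP} with $y'=e$ gives, for $1\le r\le\sqrt t$ and $|y|\le r$,
\begin{equation}\label{eq:L1}
\int|\Gamma_t(y,z)-h(y)\Gamma_t(e,z)|\,dz\le C\Bigl(\frac r{\sqrt t}\Bigr)^c\frac{Q(t)}{Q(r^2)}.
\end{equation}

\begin{lemma}\label{lem:factor}
Fix $\delta\in(0,1/2)$. With constants depending on $\delta$, the following holds uniformly in $F\in\Lip$ as $t\to\infty$.
\begin{enumerate}
\item[(i)] If $1\le r\le t^{1/2-\delta}$ and $|y|\le r$, then $\Psi_t^F(y)=h(y)\Psi_t^F(e)+O\bigl(t^{-c}Q(t)/Q(r^2)\bigr)$.
\item[(ii)] If $0\le s\le t^{1-\delta}$, then $\Psi_{t-s}^F(e)=\Psi_t^F(e)+O(t^{-c}Q(t))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $s:=t^{1-\eta}$ with $0<\eta\le\delta$. Let $\widetilde F$ be obtained from $F$ by replacing the path on $[0,s/t]$ by its value at $s/t$. By the Markov property, $\Psi_t^{\widetilde F}(y)=\int\Gamma_s(y,z)f(z)\,dz$ for a function $f$ with $|f|\le1$ that does not depend on $y$. So \eqref{eq:doubling} and~\eqref{eq:L1} give
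\[ |\Psi_t^{\widetilde F}(y)-h(y)\Psi_t^{\widetilde F}(e)|\le Ct^{-c\delta/2+a\eta}\,Q(t)/Q(r^2). \]
Choose $\eta$ so that the exponent is negative. Outside a negligible event, $|F-\widetilde F|\le t^{-\eta/3}$. Both $\Psi_t^1(y)$ and $h(y)Q(t)$ are $O(Q(t)/Q(r^2))$, and (i) follows.

(ii) In the definition of $H$, the $e$-coordinate of $W$ is independent of the argument of $\varphi$. Hence $H(y+W_u)$ has a density bounded by $C/\sqrt u$, for all $y$ and $u$. A first exit during $(t-s,t]$ requires that the value of $H$ at time $t-s$ be positive and at most $L$ times the subsequent oscillation of $W$. This oscillation is independent of the past and has mean $O(\sqrt s)$. The Markov property at time $t/2$ therefore gives
\[ Q(t-s)-Q(t)\le CQ(t/2)\sqrt{s/t}\le Ct^{-\delta/2}Q(t). \]
Moreover, the paths obtained by rescaling $e+W$ on $[0,t-s]$ and on $[0,t]$ differ by at most $t^{-\delta/3}$ outside a negligible event.
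\end{proof}

We next show that the estimates of Section~\ref{sec:lace} remain valid when admissibility is imposed.

\begin{lemma}\label{lem:kill}
There is $\varepsilon_0\in(0,1)$ such that, uniformly in $y\in\R^d$ and in the parameters of Propositions~\ref{prop:IP} and~\ref{prop:past},
\begin{equation}\label{eq:kill1}
\E_N\bigl[F(y/\sqrt n+\hat\omega^n);\ \omega[0,n]\text{ admissible for }y\bigr]=\Psi_n^F(y)+O(n^{-\varepsilon_0})
\end{equation}
and
\begin{multline}\label{eq:kill2}
\E_N\bigl[F(y/\sqrt m+\hat\beta^m);\ \omega[0,k]=\alpha,\ \beta[0,m]\text{ admissible for }y\bigr]\\
=w(\alpha)\Psi_m^F(y)+O(k^{-\varepsilon_0}/c_k).
\end{multline}
\end{lemma}
\begin{proof}
We prove~\eqref{eq:kill2}; the proof of~\eqref{eq:kill1} is identical. Put $\widetilde H(v):=H(y+\sqrt m\,v)/\sqrt m$ and $\Phi(f):=\min_{0\le t\le1}\widetilde H(f(t))$. The functional $\Phi$ is $L$-Lipschitz. We claim that
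\begin{equation}\label{eq:anti}
\Prob(|\Phi(W)|\le\rho)\le C\rho^c\qquad(\rho>0).
\end{equation}
We may assume that $\rho$ is small. On the event in question, the first time $T$ with $\widetilde H(W_T)\le\rho$ satisfies $T\le1$ and $|\widetilde H(W_T)|\le\rho$.

If $T\le1-\rho$, then $W_{T+\cdot}-W_T$ avoids the circular cone $\{v: v\cdot e+L|v^\perp|<-2\rho\}$ up to time $\rho$. Except with probability $O(\rho)$, this Brownian motion reaches distance $\rho^{2/3}$ by then. While crossing each dyadic annulus between the radii $4\rho$ and $\rho^{2/3}$, it hits the cone with conditional probability bounded below. So this case has probability $O(\rho^c)$.

If $T>1-\rho$, then either $W$ oscillates by more than $\rho^{1/3}$ on $[1-\rho,1]$, or $|\widetilde H(W_1)|\le2L\rho^{1/3}$. Since $\widetilde H(W_1)$ has a bounded density, this case has probability $O(\rho^{1/3})$. This proves~\eqref{eq:anti}.

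Now let $m^{-1/2}\le\rho\le1$ and $\psi(u):=\min(1,\max(u,0))$. The indicator that $\beta[0,m]$ is admissible for $y$ lies between $\psi(\Phi/\rho)$ and $\psi(\Phi/\rho+L+1)$, evaluated at $\hat\beta^m$. By taking positive and negative parts we may assume $F\ge0$. The products of $F(y/\sqrt m+\cdot)$ with these two functionals are bounded and $O(1/\rho)$-Lipschitz. We apply Proposition~\ref{prop:past} to both and use~\eqref{eq:anti}. The error in~\eqref{eq:kill2} is then $O((k^{-\varepsilon}/\rho+\rho^c)/c_k)$, where we may assume $\varepsilon<1$. The choice $\rho=k^{-\varepsilon/2}$ completes the proof.
\end{proof}

\section{Admissible Walks in Lipschitz Domains}\label{sec:main}

We can now combine the results of the two previous sections.

\begin{theorem}[Asymptotic analysis of admissible self-avoiding walks]\label{thm:main}
Let $d\ge5$ and let $D$ be a Lipschitz domain. There are $\varepsilon>0$ and a function $V\colon\R^d\to[0,\infty)$ such that, for every fixed $x$,
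\begin{equation}\label{eq:count}
c_n^D(x)=\bigl(V(x)+O(n^{-\varepsilon})\bigr)\,\mu^n\,Q(n).
\end{equation}
The function $V$ is positive at every free point, and it satisfies
\begin{equation}\label{eq:V}
V(x)=A\,h(x)+O\bigl(|x|^{-\varepsilon}h(|x|e)\bigr)\qquad(|x|\ge1).
\end{equation}
Moreover, for fixed $x$ and uniformly in $N\ge n$ and $F\in\Lip$,
\begin{equation}\label{eq:law}
\E_N\bigl[F(\hat\omega^n);\ \omega[0,n]\text{ admissible for }x\bigr]=\frac{V(x)}A\,\Psi_n^F(e)+O(n^{-\varepsilon}Q(n)).
\end{equation}
\end{theorem}

\begin{remark}
For free $x$ and $N=n$, formula~\eqref{eq:law} says that a uniform admissible walk and Brownian motion conditioned to stay in $D$ are, after rescaling, at bounded Lipschitz distance $O(n^{-\varepsilon})$. No scale invariance of $D$ is assumed, and $Q(n)$ need not be asymptotic to a power of $n$.
\end{remark}

\begin{proof}
Let $\mathcal A_n$ be the event that $\omega[0,n]$ is admissible for $x$, and put
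\[ u_n:=\frac{\Prob_n(\mathcal A_n)}{Q(n)},\qquad U_n:=\max(1,u_1,\dots,u_n),\qquad R:=\max(1,|x|). \]
Fix $\theta:=\varepsilon_0/(2a)$. In the first three steps, all constants are independent of $x$.

\emph{Step 1: from length $k$ to length $k^{1+\theta}$.}
Let $k\ge R^2$ be large, let $k^{1+\theta}\le n\le4k^{1+\theta}$ and $N\ge n$, and put $m:=n-k$ and $Z(t):=(x+\omega_{k+mt})/\sqrt m$. Sum~\eqref{eq:kill2}, with $y=x+\alpha_k$, over all $\alpha$ of length $k$ that are admissible for $x$. This gives
\[ \E_N[F(Z);\mathcal A_n]=\sum_\alpha w(\alpha)\Psi_m^F(x+\alpha_k)+O\bigl(k^{-\varepsilon_0}u_kQ(k)\bigr). \]
By~\eqref{eq:doubling} and the choice of $\theta$, the error is $O(k^{-\varepsilon_0/2}U_kQ(n))$.

Let $r:=2\sqrt k\log^2k$. By~\eqref{eq:osc}, the terms with $|x+\alpha_k|>r$ have negligible total weight. Define
\[ v_k:=\sum_{\alpha:\,|x+\alpha_k|\le r}w(\alpha)\,h(x+\alpha_k), \]
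which does not depend on $n$, $N$ or $F$. We have $\sum_\alpha w(\alpha)\le CU_kQ(k)$ and $Q(k)/Q(r^2)\le C\log^{4a}k$. In particular, $v_k\le CU_k\log^{4a}k$. Both parts of Lemma~\ref{lem:factor} apply with $\delta=\theta/5$, and we obtain
\[ \E_N[F(Z);\mathcal A_n]=v_k\Psi_n^F(e)+O\bigl(n^{-c}U_kQ(n)\bigr). \]
For $F=1$ this shows $\Prob_N(\mathcal A_n)\le CU_kQ(n)\log^{4a}k$. By~\eqref{eq:osc}, the paths $Z$ and $x/\sqrt n+\hat\omega^n$ differ by $O(\sqrt{k/n}\log^2n)$ outside a negligible event. Therefore
\begin{equation}\label{eq:step}
\E_N\bigl[F(x/\sqrt n+\hat\omega^n);\mathcal A_n\bigr]=v_k\Psi_n^F(e)+O\bigl(n^{-c}U_kQ(n)\bigr).
\end{equation}

\emph{Step 2: convergence.}
For $F=1$ and $N=n$, formula~\eqref{eq:step} reads $u_n=v_k+O(n^{-c}U_k)$. Let $n_0:=\lceil C_0R^{2+2\theta}\rceil$ with a large constant $C_0$. If $n_0\le n\le n'\le2n$, then the same value $k=\lfloor n^{1/(1+\theta)}\rfloor$ can be used for $n$ and $n'$. Thus
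\[ |u_{n'}-u_n|\le Cn^{-c}U_n. \]
It follows that $U_{2n}\le(1+Cn^{-c})U_n$. The product of these factors over $n=2^jn_0$ is bounded, so $\sup_nU_n\le CU_{n_0}$. Consequently $u_n$ has a limit $u_\infty$, and
\begin{equation}\label{eq:limit}
|u_n-u_\infty|\le Cn^{-c}U_{n_0}\qquad(n\ge n_0).
\end{equation}
We set $V(x):=Au_\infty$. Then~\eqref{eq:count} follows from~\eqref{eq:HS1}. Also $v_k=u_\infty+O(n^{-c}U_{n_0})$, so~\eqref{eq:law} follows from~\eqref{eq:step}.

\emph{Step 3: distant starting points.}
For $n\le R^2$ we trivially have $u_n\le1/Q(R^2)$. For $R^2\le n\le n_0$, the estimates \eqref{eq:doubling}, \eqref{eq:L1} and~\eqref{eq:kill1} give
\[ |u_n-h(x)|\le\frac C{Q(R^2)}\Bigl[\Bigl(\frac R{\sqrt n}\Bigr)^c+n^{-\varepsilon_0}\Bigl(\frac n{R^2}\Bigr)^a\Bigr]. \]
The second term in brackets is $O(R^{-2\varepsilon_0+2a\theta})=O(R^{-\varepsilon_0})$. Hence $U_{n_0}\le C/Q(R^2)$ and $u_{n_0}=h(x)+O(R^{-c}/Q(R^2))$. Together with \eqref{eq:doubling} and~\eqref{eq:limit}, this proves~\eqref{eq:V}.

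\emph{Step 4: positivity.}
Let $x$ be free. By~\eqref{eq:V} and Harnack's inequality, $V(x')>0$ if $x'\in x+\Z^d$ is within distance $\sqrt d$ of $te$ and $t$ is large. The set $\{H>2L\sqrt d\}$ is path-connected, and a curve in it can be followed by a lattice path in $D$. As $x$ is free, there is a self-avoiding lattice path $\Lambda$ from $x$ to such a point $x'$ whose vertices after the first lie in $D$. From now on, constants may depend on $\Lambda$.

Let $\omega$ be of length $n$ and admissible for $x'$. Let $\Lambda_i=x'+\omega_j$ be the first vertex of $\Lambda$ that lies on $x'+\omega$. Following $\Lambda$ up to this vertex and $x'+\omega$ afterwards yields a self-avoiding walk of length $n-j+i$ that is admissible for $x$. This walk, $i$ and $\omega[0,j]$ determine $\omega$.

The walks with $j>n/2$ can be cut at the times $\lfloor n/4\rfloor$ and $j$. By \eqref{eq:HS2} and~\eqref{eq:count}, there are $O(\mu^nQ(n)n^{-5/4})$ of them. For the others, \eqref{eq:HS2} bounds the total weight of the discarded segments $\omega[0,j]$. Hence
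\[ \frac{c_n^D(x')}{\mu^n}\le C\max_{n/2\le l\le n+C}\frac{c_l^D(x)}{\mu^l}+O\bigl(n^{-5/4}Q(n)\bigr). \]
Dividing by $Q(n)$ and letting $n\to\infty$ gives $V(x')\le CV(x)$, so $V(x)>0$.
\end{proof}

\section{Cones and Bidirectional Ballot Conditions}\label{sec:cones}

From now on, $D=K$ is a Lipschitz cone. By uniqueness, $h$ is homogeneous of some degree $p>0$. Separation of variables shows that $p(p+d-2)$ is the first Dirichlet eigenvalue of the spherical Laplacian on the cross-section of $K$.

The next lemma is classical in substance, see \cite{BaS,DuW}. We derive the form we need from Lemma~\ref{lem:factor}.

\begin{lemma}\label{lem:meander}
There are $\kappa>0$ and a random continuous path $M$ starting at $0$, the \emph{Brownian meander} of $K$, such that uniformly in $F\in\Lip$,
\[ t^{p/2}\Psi_t^F(e)=\kappa\,\E F(M)+O(t^{-c}). \]
The endpoint $M(1)$ has a density. For every $\delta>0$, the event $\max_u|M(u)-ue|\le\delta$ has positive probability.
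\end{lemma}
\begin{proof}
For $1\le\lambda\le2$, scaling and Lemma~\ref{lem:factor}(i) give
\[ \Psi_t^F(e)=\Psi_{\lambda^2t}^F(\lambda e)=\lambda^p\Psi_{\lambda^2t}^F(e)+O(t^{-c}Q(t)). \]
For $F=1$, this says that $t^{p/2}Q(t)$ changes by a factor $1+O(t^{-c})$ between $t$ and $4t$. So it converges at a polynomial rate to some $\kappa\in(0,\infty)$. For general $F$, it shows that the probability laws $F\mapsto\Psi_t^F(e)/Q(t)$ are Cauchy at a polynomial rate in the bounded Lipschitz metric. This metric is complete, which defines $M$.

We have $\Gamma_t(e,z)\le CQ(t/2)t^{-d/2}$. So $M(1)$ has a bounded density, and it lies in $K$ almost surely.

For the last claim, consider $e/\sqrt t+W$ conditioned to stay in $K$ up to time $s$. As $t\to\infty$, it converges to $\sqrt s\,M(\cdot/s)$. Fix a small $s<\delta/3$. Then, with probability at least $1/2$ for large $t$, the conditioned path stays within $\delta/3$ of $0$ and ends at a point $z$ of a fixed compact subset of $K$. From there, Brownian motion stays in $K$ and within $\delta/3$ of $u\mapsto z+(u-s)e$ up to time $1$ with probability bounded below. Since $Q(st)\ge Q(t)$, the closed event in question has probability bounded below under the approximating laws, and hence under their limit.
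\end{proof}

Theorem~\ref{thm:main} and Lemma~\ref{lem:meander} immediately give the following result.

\begin{theorem}[Self-avoiding walks in cones]\label{thm:cone}
Let $d\ge5$, let $K$ be a Lipschitz cone, and let $x$ be free. Then
\[ c_n^K(x)=\kappa V(x)\,\mu^n\,n^{-p/2}\,\bigl(1+O(n^{-\varepsilon})\bigr) \]
with $\kappa V(x)>0$. For a uniformly chosen admissible walk of length $n$, the path $\hat\omega^n$ converges in distribution to $M$.
\end{theorem}

\begin{remark}
For the positive orthant, $h$ is a multiple of $v_1\cdots v_d$, so $p=d$. For the ballot chamber $v_1>\dots>v_m$ with $2\le m\le d$ candidates, $h$ is a multiple of the Vandermonde determinant, so $p=m(m-1)/2$.
\end{remark}

We turn to bidirectional walks. Let $M'$ be an independent copy of $M$, and define
\[ G(f,f'):=\min_{0\le t\le1}H\bigl(f(1)+f'(1)-f'(t)\bigr),\qquad \mathcal B:=\{G(M,M')>0,\ G(M',M)>0\}. \]

\begin{theorem}[Bidirectional self-avoiding walks]\label{thm:bi}
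Let $d\ge5$, let $K$ be a Lipschitz cone, and let $x$ and $y$ be free. Then
\[ \lim_{n\to\infty}\frac{b_n^K(x,y)\,c_n}{c_n^K(x)\,c_n^K(y)}=\lambda_K:=2^p\,\Prob(\mathcal B)>0. \]
In particular, $b_n^K(x,y)\sim\lambda_K\kappa^2A^{-1}V(x)V(y)\,\mu^nn^{-p}$. For a uniformly chosen bidirectional walk, $\omega_n/\sqrt n$ converges in distribution to $(M(1)+M'(1))/\sqrt2$ conditioned on $\mathcal B$.
\end{theorem}
\begin{proof}
Let $g:=\lceil n^{1/3}\rceil$ and $k:=\lfloor(n-g)/2\rfloor$. Let $Y$ and $Y'$ be the rescalings of $\omega[0,k]$ and $\omega^*[0,k]$ to the time interval $[0,1]$, with space divided by $\sqrt k$. Let $\nu_n$ be $Q(k)^{-2}$ times the $\Prob_n$-law of $(Y,Y')$, restricted to the event that these two walks are admissible for $x$ and $y$, respectively. Define $\nu_n'$ and $\nu_n''$ in the same way, but with the two walks drawn from $\Prob_n^k\otimes\Prob_n^k$ and from $\Prob_k\otimes\Prob_k$.

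By \eqref{eq:law} and Lemma~\ref{lem:meander}, both $\nu_n'$ and $\nu_n''$ converge weakly to $A^{-2}V(x)V(y)$ times the law of $(M,M')$. By domination, $\nu_n\le C\nu_n''$. We show that $\nu_n-\nu_n'\to0$ in total variation.

Fix $\delta\in(0,1/8)$, let $\ell:=\lfloor\delta n\rfloor$, and consider the closed set
\[ \mathcal Z_\delta:=\Bigl\{(f,f'):|f(1)+f'(1)|\le\delta+\max_{t\le3\delta}|f(t)|+\max_{t\le3\delta}|f'(t)|\Bigr\}. \]
The upper limits of $\nu_n(\mathcal Z_\delta)$ and $\nu_n'(\mathcal Z_\delta)$ are at most $C\,\Prob((M,M')\in\mathcal Z_\delta)$. This tends to $0$ with $\delta$, because $M(1)+M'(1)\ne0$ almost surely. It therefore suffices to compare the two measures outside $\mathcal Z_\delta$. There, for large $n$, the segments $\omega[0,\ell]$ and $\omega[n-\ell,n]$ of any nearest-neighbor path are disjoint.

Fix admissible values $\omega[0,\ell]=\alpha$ and $\omega^*[0,\ell]=\alpha'$, and let $\beta$ be the middle part, of length $n-2\ell$. Outside $\mathcal Z_\delta$ we have $S(\omega)=S(\alpha\beta)S(\alpha'\beta^*)$. So on this set, $\Prob_n$ gives $\beta$ the measure
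\[ \frac{c_{n-2\ell}}{c_n}\,S(\alpha\beta)\,S(\alpha'\beta^*)\,\Prob_{n-2\ell}. \]
By~\eqref{eq:hit}, with both $k$ and $g$ there equal to $\ell$, the two indicators can be replaced by $I_\alpha:=S(\alpha\,\beta[0,\ell])$ and $I_{\alpha'}:=S(\alpha'\beta^*[0,\ell])$. The error in total variation is $O(\mu^{-2\ell}\ell^{-1/4})$. By Lemma~\ref{lem:mix}, the resulting measure of the pair $(\beta[0,k-\ell],\beta^*[0,k-\ell])$ is
\[ \bigl(\mu^{-\ell}I_\alpha\Prob_{n-\ell}^{k-\ell}\bigr)\otimes\bigl(\mu^{-\ell}I_{\alpha'}\Prob_{n-\ell}^{k-\ell}\bigr)+o(\mu^{-2\ell}), \]
uniformly in $\alpha$ and $\alpha'$.

By \eqref{eq:HS1} and~\eqref{eq:hit}, the first factor differs by $o(\mu^{-\ell})$ from the measure that $\Prob_n^k$ gives to the continuations of $\alpha$. The same holds for the second factor and $\alpha'$. For fixed $\delta$, there are $O(\mu^{2\ell}Q(k)^2)$ admissible pairs $(\alpha,\alpha')$. Summing over them shows that $\nu_n-\nu_n'\to0$ outside $\mathcal Z_\delta$. Hence $\nu_n$ has the same weak limit as $\nu_n'$.

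It remains to impose the constraints after time $k$. The gap between the two halves has at most $g+1$ steps. Since $H$ is homogeneous and Lipschitz,
\[ k^{-1/2}\min_{k<i\le n}H(x+\omega_i)=G(Y,Y')+O(g/\sqrt k), \]
and symmetrically for $\omega^*$. Given $M'$, the value $G(M,M')$ is a function of $M(1)$ that increases strictly in the direction $e$. As $M(1)$ has a density, $G(M,M')\ne0$ almost surely. Weak convergence now gives
\[ \frac{b_n^K(x,y)}{c_n}=\bigl(A^{-2}V(x)V(y)\,\Prob(\mathcal B)+o(1)\bigr)Q(k)^2, \]
and $Q(k)^2\sim2^pQ(n)^2$.

If $M$ and $M'$ both stay within $1/(4L)$ of the path $u\mapsto ue$, then both values of $G$ are at least $1/4$. So $\Prob(\mathcal B)>0$ by Lemma~\ref{lem:meander}. The limit law of $\omega_n=\sqrt k\,(Y(1)+Y'(1))+O(g)$ follows from the same weak convergence.
\end{proof}

\begin{remark}
For a half-space, $\mathcal B$ involves only two one-dimensional meanders. Cutting a simple random walk on $\Z$ into two independent halves and applying~\cite{Bolt} leads to the same event. For that walk, the two-sided probability is $B_n/2^n\sim1/(4n)$ and the one-sided probability is asymptotic to $1/\sqrt{2\pi n}$. Hence $\lambda_K=\pi/2$ in this case, and the rescaled height $\omega_n\cdot e/(\sigma\sqrt n)$ has the limiting density $\chi$ of \cite[Theorem~3]{HHPW}.
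\end{remark}

Finally, the exponents in Theorem~\ref{thm:cone} can be irrational. This determines the nature of the generating function.

\begin{corollary}[Self-avoiding walks in wedges]\label{cor:wedge}
Let $d\ge5$ and $0<\vartheta<2\pi$, let $K=\{v\in\R^d:0<\arg(v_1+iv_2)<\vartheta\}$, and let $x$ be free. Then
\[ c_n^K(x)=\kappa V(x)\,\mu^n\,n^{-\pi/(2\vartheta)}\bigl(1+O(n^{-\varepsilon})\bigr). \]
If $\vartheta/\pi$ is irrational, then $\sum_{n\ge0}c_n^K(x)z^n$ is not D-finite. This is the case whenever $\tan\vartheta$ is rational and $\vartheta$ is not a multiple of $\pi/4$, for example in the wedge $0<v_2<2v_1$.
\end{corollary}
\begin{proof}
Here $h$ is a multiple of $\operatorname{Im}(v_1+iv_2)^{\pi/\vartheta}$, so $p=\pi/\vartheta$ in Theorem~\ref{thm:cone}. By \cite[Theorem~3]{BRS}, an integer sequence asymptotic to $C\rho^nn^\gamma$, with $C>0$ and $\gamma$ irrational, does not have a D-finite generating function. The last claim holds because the only rational values of the tangent at rational multiples of $\pi$ are $0$ and $\pm1$.
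\end{proof}

\begin{thebibliography}{99}
\bibitem{BaS} R.~Ba\~nuelos and R.~G. Smits, \emph{Brownian motion in cones}, Probab. Theory Related Fields \textbf{108} (1997), 299--319.
\bibitem{Bolt} E.~Bolthausen, \emph{On a functional central limit theorem for random walks conditioned to stay positive}, Ann. Probab. \textbf{4} (1976), 480--485.
\bibitem{BRS} A.~Bostan, K.~Raschel, and B.~Salvy, \emph{Non-D-finite excursions in the quarter plane}, J. Combin. Theory Ser. A \textbf{121} (2014), 45--63.
\bibitem{BP} M.~Bousquet-M\'elou and Y.~Ponty, \emph{Culminating paths}, Discrete Math. Theor. Comput. Sci. \textbf{10} (2008), no.~2, 125--152.
\bibitem{BrS} D.~Brydges and T.~Spencer, \emph{Self-avoiding walk in 5 or more dimensions}, Comm. Math. Phys. \textbf{97} (1985), 125--148.
\bibitem{Cardy} J.~L. Cardy, \emph{Critical behaviour at an edge}, J. Phys. A \textbf{16} (1983), 3617--3628.
\bibitem{DW} D.~Denisov and V.~Wachtel, \emph{Random walks in cones}, Ann. Probab. \textbf{43} (2015), 992--1044.
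\bibitem{DZ} D.~Denisov and K.~Zhang, \emph{Markov chains in the domain of attraction of Brownian motion in cones}, arXiv:2309.16311.
\bibitem{DN} D.~Dolgopyat and P.~N\'andori, \emph{Nonequilibrium density profiles in Lorentz tubes with thermostated boundaries}, Comm. Pure Appl. Math. \textbf{69} (2016), 649--692.
\bibitem{DP} H.~Duminil-Copin and R.~Panis, \emph{An alternative approach for the mean-field behaviour of weakly self-avoiding walks in dimensions $d>4$}, arXiv:2410.03649.
\bibitem{DuW} J.~Duraj and V.~Wachtel, \emph{Invariance principles for random walks in cones}, Stochastic Process. Appl. \textbf{130} (2020), 3920--3942.
\bibitem{GT} A.~J. Guttmann and G.~M. Torrie, \emph{Critical behaviour at an edge for the SAW and Ising model}, J. Phys. A \textbf{17} (1984), 3539--3552.
\bibitem{GSC} P.~Gyrya and L.~Saloff-Coste, \emph{Neumann and Dirichlet heat kernels in inner uniform domains}, Ast\'erisque \textbf{336} (2011).
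\bibitem{HHPW} B.~Hackl, C.~Heuberger, H.~Prodinger, and S.~Wagner, \emph{Analysis of bidirectional ballot sequences and random walks ending in their maximum}, arXiv:1503.08790.
\bibitem{HW} J.~M. Hammersley and S.~G. Whittington, \emph{Self-avoiding walks in wedges}, J. Phys. A \textbf{18} (1985), 101--111.
\bibitem{HS1} T.~Hara and G.~Slade, \emph{Self-avoiding walk in five or more dimensions. I. The critical behaviour}, Comm. Math. Phys. \textbf{147} (1992), 101--136.
\bibitem{HS2} T.~Hara and G.~Slade, \emph{The lace expansion for self-avoiding walk in five or more dimensions}, Rev. Math. Phys. \textbf{4} (1992), 235--327.
\bibitem{JPR} E.~J. Janse van Rensburg, T.~Prellberg, and A.~Rechnitzer, \emph{Partially directed paths in a wedge}, J. Combin. Theory Ser. A \textbf{115} (2008), 623--650.
\bibitem{Lawler} G.~F. Lawler, \emph{The infinite self-avoiding walk in high dimensions}, Ann. Probab. \textbf{17} (1989), 1367--1376.
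\bibitem{Liu} Y.~Liu, \emph{A general approach to massive upper bound for two-point function with application to self-avoiding walk torus plateau}, arXiv:2310.17321.
\bibitem{MS} N.~Madras and G.~Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, Boston, 1993.
\bibitem{MuS} S.~Mustapha and M.~Sifi, \emph{Discrete harmonic functions in Lipschitz domains}, Electron. Commun. Probab. \textbf{24} (2019).
\bibitem{Rech} A.~Rechnitzer, \emph{Haruspicy 2: The anisotropic generating function of self-avoiding polygons is not D-finite}, J. Combin. Theory Ser. A \textbf{113} (2006), 520--546.
\bibitem{Slade} G.~Slade, \emph{The Lace Expansion and its Applications}, Lecture Notes in Math. 1879, Springer, 2006.
\bibitem{Var} N.~Th. Varopoulos, \emph{Potential theory in Lipschitz domains}, Canad. J. Math. \textbf{53} (2001), 1057--1120.
\bibitem{Zhao} Y.~Zhao, \emph{Constructing MSTD sets using bidirectional ballot sequences}, J. Number Theory \textbf{130} (2010), 1212--1220.
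\end{thebibliography}

\end{document}
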